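\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\avg}{\operatorname*{avg}}
\newcommand{\cD}{\mathcal D}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\begin{document}

\begin{center}
{\LARGE\bf Parabolic classes and collapse\\[2mm]
of hyperk\"ahler manifolds}
\end{center}
\begin{center}
Claude\\
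Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $M$ be a simple hyperk\"ahler manifold of complex dimension $2n$,
with $b_2\geq 5$. We prove that every collapsed Gromov--Hausdorff
limit of hyperk\"ahler metrics on $M$, rescaled to diameter one, has
dimension $1,\dots,n$, $2n$ or $3n$. The dimension of the limit, and
the diameter of an arbitrary hyperk\"ahler metric up to a bounded
factor, are computed from at most three short integral parabolic
classes. It follows that every sufficiently collapsed hyperk\"ahler
manifold is fibered by special Lagrangian tori. For $n=2$ all the
dimensions $1,2,4,6$ occur. We also deduce a uniqueness theorem for
positive currents in parabolic nef classes.
\end{abstract}

{\scriptsize\tableofcontents}

\section{Introduction}

\subsection{Hyperk\"ahler manifolds and their metrics}

\begin{definition}
In this paper a {\bf hyperk\"ahler manifold} is a simply connected
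compact K\"ahler manifold $M$ whose space of holomorphic 2-forms is
spanned by a symplectic form $\Omega$. We write $\dim_\C M=2n$, and we
always assume $b_2(M)\geq5$, as is the case in all known examples.
\end{definition}

\begin{definition}
A {\bf hyperk\"ahler metric} is a Ricci-flat K\"ahler metric $g$ on
such a manifold. It has volume 1, unless its K\"ahler class is
specified. Its diameter is denoted by $D(g)$, and its volume measure,
normalized to have mass 1, by $\mu$. The metric is K\"ahler for a
2-sphere of complex structures, which are called {\bf induced}.
\end{definition}

\begin{definition}
A sequence of hyperk\"ahler metrics $g_i$ of volume 1 {\bf collapses}
if $D(g_i)\to\infty$. A {\bf limit} of a sequence is a measured
Gromov--Hausdorff limit $Y$ of a subsequence, rescaled to diameter 1.
By \cite{CC2,CN} there is an integer $k$ such that at almost every
point of $Y$ the tangent cone is $\R^k$ with its Lebesgue measure.
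This integer is the {\bf dimension} of $Y$.
\end{definition}

We write $A\asymp B$ if $A/B$ is bounded above and below by positive
constants. The letters $c,C$ denote positive constants which may
change from line to line.

\subsection{The Bogomolov--Beauville--Fujiki form and short classes}

The lattice $\Lambda=H^2(M,\Z)$ carries the
Bogomolov--Beauville--Fujiki form $q$. It is integral, of signature
$(3,b_2-3)$, and $\int_M v^{2n}$ is a fixed positive multiple of
$q(v,v)^n$ (see \cite{H}). We abbreviate $q(v,v)$ to $q(v)$. Following
\cite{V1}, a class with $q(v)=0$ is called {\bf parabolic}.

\begin{definition}
The {\bf period} of a hyperk\"ahler metric with K\"ahler form $\omega$
is the positive 3-plane
$P=\langle\omega,\operatorname{Re}\Omega,\operatorname{Im}\Omega\rangle
\subset\Lambda_\R$. Any positive 3-plane defines a Euclidean norm
\[
|v|_P^2=q(v_+)-q(v_-),\qquad v=v_++v_-,\quad v_+\in P,\ v_-\in P^\perp .
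\]
\end{definition}

One has $|q(v,w)|\leq|v|_P|w|_P$. Therefore the integral classes of
norm less than 1 are parabolic and pairwise orthogonal.

\begin{definition}
Denote by $I(g)\subset\Lambda_\Q$ the isotropic subspace spanned by
the integral classes of norm less than 1. Its dimension is at most 3.
For $j=1,2,3$, let $\epsilon_j(g)$ be the smaller of 1 and the $j$-th
successive minimum of $(\Lambda,|\cdot|_P)$. Thus
$\epsilon_1\leq\epsilon_2\leq\epsilon_3\leq1$.
\end{definition}

\subsection{The hyperk\"ahler SYZ conjecture}

Verbitsky \cite{V1} studied positive currents in parabolic nef classes
as an approach to the hyperk\"ahler SYZ conjecture. The conjecture has
now been proved, in two recent preprints.

\begin{theorem}[{\cite[Theorem 1.2]{EM}, \cite{OAI}}]\label{SYZ}
A non-trivial parabolic nef line bundle on a hyperk\"ahler manifold is
semiample, and defines a holomorphic Lagrangian fibration.
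\end{theorem}

The base of such a fibration has complex dimension $n$, by
Matsushita's theorem \cite{Mat}. Its fibers are special Lagrangian for
another induced complex structure.

\begin{remark}\label{finite}
By Theorem \ref{SYZ} and \cite{EFGMS}, there are finitely many
deformation types with $b_2\geq5$ in each dimension
\cite[Corollary 1.3]{EM}. We fix one of them. The constants in our main
results then depend, in fact, only on $n$.
\end{remark}

The picture of Strominger, Yau and Zaslow is a statement about
metrics: a Ricci-flat metric which collapses should be fibered by
special Lagrangian tori. This is proved in \cite[Corollary 1.4]{EM}
for polarized maximal degenerations. For arbitrary hyperk\"ahler
metrics two questions remain. Is every collapse caused by integral
parabolic classes? And is there a metric counterpart of Matsushita's
theorem, which restricts the dimension of the limit?

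\subsection{Collapse and parabolic classes}

We answer both questions. To each 3-dimensional isotropic subspace
$I\subset\Lambda_\Q$ we attach an integer $e(I)\in\{0,\dots,n\}$,
invariant under monodromy. It measures how far the base of a
Lagrangian fibration degenerates at the cusp $I$
(Definition \ref{def-e}).

\begin{theorem}\label{main-dim}
Every limit $Y$ of a collapsing sequence of hyperk\"ahler metrics
satisfies
\[
\dim Y\in\{1,2,\dots,n\}\cup\{2n,3n\}.
\]
More precisely, a sequence collapses if and only if $\epsilon_1\to0$.
Pass to a subsequence along which the $\epsilon_j$ and the ratios
$\epsilon_j/\epsilon_3$ converge, and along which $e=e(I(g_i))$ is
constant if $\epsilon_3\to0$. Then $\dim Y$ is given by the table
\[
\begin{array}{l|l}
\epsilon_1\to0,\ \ \epsilon_2\not\to0 & 2n\\
\epsilon_2\to0,\ \ \epsilon_3\not\to0 & n\\
\epsilon_3\to0,\ \ e>0 & e\\
\epsilon_3\to0,\ \ e=0 & n\cdot\#\{j\ |\ \epsilon_j/\epsilon_3\not\to0\}.
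\end{array}
\]
\end{theorem}

\begin{theorem}\label{main-diam}
For all hyperk\"ahler metrics of volume 1,
\[
D(g)^2\asymp
\begin{cases}
\dfrac{\epsilon_3}{\epsilon_1\epsilon_2}
&\text{if }\dim I(g)=3\text{ and }e(I(g))=0,\\[3mm]
\dfrac{1}{\epsilon_1\epsilon_2\epsilon_3}&\text{otherwise.}
\end{cases}
\]
\end{theorem}

\begin{theorem}\label{main-syz}
There is a constant $D_0(n)$ with the following property. If a
hyperk\"ahler metric $g$ of volume 1 has diameter at least $D_0(n)$,
then $M$ admits a holomorphic Lagrangian fibration for one of the
complex structures induced by $g$. Hence $(M,g)$ is fibered by special
Lagrangian tori, with singular fibers allowed. The fibration is
defined by a shortest non-zero integral class.
\end{theorem}

\begin{example}
Both cases of Theorem \ref{main-diam} are visible on the flat
orbifolds $T^4/\pm1$, which are limits of K3 surfaces. Take a
rectangular torus with sides $(a^{-3},a,a,a)$, or with sides
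$(a^3,a^{-1},a^{-1},a^{-1})$, and let $a\to0$. In both cases
$\epsilon_1\asymp\epsilon_2\asymp\epsilon_3\asymp a^2$. The squared
diameters are of order $a^{-6}$ and $a^{-2}$, and the limits have
dimensions 1 and 3.
\end{example}

Symmetric powers of K3 surfaces suggest only the dimensions $n$, $2n$
and $3n$. However, smaller ones occur. In Subsection \ref{examples} we
show that a hyperk\"ahler manifold of complex dimension 4 can collapse
to a one-dimensional space. In Subsection \ref{currents} we return to
the setting of \cite{V1}, and prove that a parabolic nef class
contains only one closed positive current unless it lies in a rational
isotropic subspace of a specified kind.

For K3 surfaces the collapsed limits are known. Collapse to dimensions
2, 3 and 1 was constructed in \cite{GW,Fo,HSVZ}. Sun and Zhang
\cite{SZ} classified all limits. Odaka and Oshima \cite{OO}
conjectured how they depend on the periods, and this was proved in
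\cite{OT}. In higher dimension, to our knowledge, only special
families have been treated: Lagrangian fibrations with shrinking
fibers \cite{GTZ,TZ}, and polarized degenerations \cite{OO,LT,EM}.

The proofs use no curvature bounds, and have two parts. First, the
volumes of balls in two hyperk\"ahler metrics are compared in terms of
their periods alone (Theorem \ref{comparison}). Together with
reduction theory, this reduces everything to finitely many algebraic
families. Second, in these families the metric is comparable, in the
$L^1$ sense, to a flat box on a set of definite measure
(Proposition \ref{boxes}). The idea of bounding Ricci-flat distances
by intersection numbers, and then applying the Bishop--Gromov theorem,
comes from the diameter estimates of Li and Tosatti \cite{LT}; compare
also \cite{DPS}. We extend it to all scales and to two-parameter
families.

\begin{remark}
We determine the dimension of the limits, not their isometry type. For
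$n>2$ we do not determine which values of $e$ occur. Theorem \ref{SYZ}
is used only for cusps with $\dim I=3$, in Theorem \ref{main-syz}, and
in Remark \ref{finite}.
\end{remark}

\section{Hyperk\"ahler geometry: preliminary results}

\subsection{Periods and the K\"ahler cone}

Fix a connected component of the moduli space of marked manifolds, and
let $\Gamma\subset O(\Lambda)$ be its monodromy group. All metrics are
taken on members of this component. We use the following standard
facts.

\begin{theorem}[\cite{H,V2,Mar,AV1,AV2,AV3}]\label{torelli}\hfill
\begin{description}
\item[(i)] The group $\Gamma$ has finite index in $O(\Lambda)$.
\item[(ii)] There are a constant $B$ and a $\Gamma$-invariant set of
primitive classes $z\in\Lambda$ with $-B\leq q(z)<0$, called {\bf MBM
classes}, with the following property. The K\"ahler cone of any member
is a connected component of the complement, in the positive cone, of
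the hyperplanes $z^\perp$ with $z$ of type $(1,1)$.
\item[(iii)] A positive 3-plane is a period if and only if it is
orthogonal to no MBM class. Two metrics with the same period are
isometric. Periods near that of $g$ are realized by metrics close to
$g$ in the smooth topology.
\end{description}
\end{theorem}

The next observation is used for maximal degenerations in
\cite{OO,EM}.

\begin{claim}\label{nef}
Let $g$ have period $P$, and let $l\in\Lambda$ be a non-zero parabolic
class with $|l|_P^2<2/B$. Then $l$ is a nef $(1,1)$-class for the
induced complex structure whose K\"ahler class is a positive multiple
of $l_+$.
\end{claim}

\begin{proof}
Write $l=2^{-1/2}|l|_P(\omega+\alpha)$, with $\omega\in P$,
$\alpha\in P^\perp$ and $q(\omega)=-q(\alpha)=1$. In the given complex
structure $l$ has type $(1,1)$, and lies on the boundary of the
positive cone. Let $z$ be an MBM class of type $(1,1)$ with
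$x=q(z,\omega)>0$. Then $z=x\omega+z_-$ and $|z_-|_P^2\leq x^2+B$.
Hence
\[
q(z,l)\geq 2^{-1/2}|l|_P\bigl(x-\sqrt{x^2+B}\bigr)>-1 .
\]
The left side is an integer, so it is non-negative. Thus no wall
separates $l$ from $\omega$.
\end{proof}

\subsection{Reduction theory}

\begin{definition}
For positive 3-planes $P,P'$ with $q$-orthonormal bases $v_i$, $v_j'$,
put $\Delta(P,P')=|\det q(v_i,v'_j)|$.
\end{definition}

By the singular value decomposition the bases can be chosen so that
\begin{equation}\label{svd}
q(v_i,v_j')=\delta_{ij}c_j,\qquad c_j\geq1,\qquad \Delta=c_1c_2c_3 .
\end{equation}
On a family of pairs, $\Delta$ is bounded if and only if the norms
$|\cdot|_P$ and $|\cdot|_{P'}$ are uniformly equivalent. In that case
we write $P\sim P'$.

Let $r$ be the maximal dimension of an isotropic subspace of
$\Lambda_\Q$. Then $1\leq r\leq3$.

\begin{definition}
A {\bf frame} consists of $r$ mutually orthogonal pairs of rational
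parabolic classes $l_j,l_j^*$ with $q(l_j,l_j^*)=1$, together with a
positive subspace $P_0$ of dimension $3-r$ orthogonal to them. For
$t=(t_1,t_2,t_3)$, with $t_j=0$ for $j>r$, put
\[
P(t)=P_0\oplus\bigl\langle\,\exp(t_j)\,l_j+\exp(-t_j)\,l_j^*
\ \big|\ j\leq r\,\bigr\rangle .
\]
\end{definition}

For the norm of $P(t)$ the vectors $l_j,l_j^*$ are pairwise
orthogonal, of lengths $\exp(-t_j)$ and $\exp(t_j)$. On their
orthogonal complement the norm does not depend on $t$. Moreover,
\begin{equation}\label{flat}
\Delta(P(t),P(t'))=\prod_j\cosh(t_j-t_j')\asymp\exp\|t-t'\|,
\qquad \|t\|=\sum_j|t_j| .
\end{equation}

The symmetric space of $O(\Lambda_\R)$ is covered by the
$\Gamma$-translates of finitely many Siegel sets, and each Siegel set
stays at bounded distance from a Weyl chamber. This gives the
following statement.

\begin{theorem}[\cite{B}]\label{siegel}
There are finitely many frames such that every positive 3-plane $P$
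satisfies $\gamma P\sim P(t)$ for some $\gamma\in\Gamma$, one of these
frames, and some $t_1\geq t_2\geq t_3\geq0$. The implied bound is
uniform.
\end{theorem}

(If $r=3$ and $b_2=6$, the Weyl chamber is $t_1\geq t_2\geq|t_3|$, and
one adds the frames with $l_3$ and $l_3^*$ exchanged.) A frame is
rational, so in this situation
\begin{equation}\label{eps}
\epsilon_j\asymp\exp(-t_j).
\end{equation}
If $t_3$ is large, the short classes of $\gamma P$ span
$\langle l_1,l_2,l_3\rangle$.

\subsection{Degenerations with prescribed periods}

By a {\bf degeneration} we mean a smooth projective family $X_\tau$ of
hyperk\"ahler manifolds over an algebraic curve with one point
removed, where $\tau$ is a local parameter at that point. We only use
the fibers with $\tau=\exp(-y)$, where $y\geq y_0$ is large. The
degeneration has {\bf depth} $p$ if
$\int_{X_\tau}|\Theta_\tau|^2\asymp y^p$ for some algebraic family
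$\Theta_\tau$ of holomorphic volume forms.

\begin{proposition}\label{families}
Fix a frame. There exist degenerations with a relatively ample class
$h$ and the following properties.
\begin{description}
\item[(a)] The depth is $2n$, and the metric in the class $h$ has
period $\sim P(\log y,0,0)$.
\item[(b)] (If $r\geq2$.) The depth is $n$, and the metric in the
class $h$ has period $\sim P(\frac12\log y,\frac12\log y,0)$.
\item[(c)] (If $r=3$.) The depth is $n$. A multiple $l$ of $l_3$
defines a Lagrangian fibration on the fibers. For $0<s\leq1$, the
metric in the class $l+sh$ has period
$\sim P(\frac12\log y,\frac12\log y,-\frac12\log s)$.
\end{description}
\end{proposition}

\begin{proof}
In case (a), choose a positive integral class $h$ orthogonal to
$l_1,l_1^*$, and put $U=\Q h$, $J=\langle l_1\rangle$. In case (b),
choose $h$ orthogonal also to $l_2,l_2^*$, and put $U=\Q h$,
$J=\langle l_1,l_2\rangle$. In case (c), put
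$U=\langle l_3,l_3^*\rangle$ and $J=\langle l_1,l_2\rangle$, and let
$h$ be a multiple of $l_3+s_0l_3^*$ with $s_0>0$ small and rational.
The plane $U$ contains only finitely many MBM classes, because their
squares are bounded and $U$ is split. We choose $s_0$ so that $h$ is
orthogonal to none of them.

In all cases $U^\perp$ has two positive directions and contains $J$.
For a very general Hodge structure on $U^\perp$ the rational Picard
group is $U$. By the Torelli theorem for polarized manifolds
\cite{Mar}, a dense Zariski open subset of an arithmetic quotient of
the period domain of $U^\perp$ parametrizes manifolds on which $h$ is
ample. In the Baily--Borel compactification, take a curve through a
very general point and through a point of the boundary component of
$J$. After a finite base change we obtain a degeneration. Its
monodromy is unipotent, with weight filtration
$J\subset J^\perp\subset U^\perp$. The weights are $0,2,4$ in case
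(a), and $1,2,3$ in the other cases.

By Schmid's theorems \cite{S}, the squared Hodge norm on $U^\perp$ is
uniformly equivalent to $\sum_w y^{w-2}|v_w|^2$, where $v=\sum v_w$ is
any fixed splitting of the weight filtration. The frame provides such
a splitting, and the assertions about periods follow. Also, a
generator $\Omega_\tau$ of the extended Hodge line bundle has
$q(\Omega_\tau,\overline\Omega_\tau)\asymp y^2$ in case (a), and
$\asymp y$ otherwise. Taking $\Theta_\tau=\Omega_\tau^n$ gives the
depth.

In case (c), the squared norm of $l_3$ for the metric in the class $h$
equals $s_0$. For small $s_0$ the class $l_3$ is therefore nef, by
Claim \ref{nef}. By Theorem \ref{SYZ} it defines a Lagrangian
fibration on a very general fiber. It then does so on the generic
fiber, and hence on all but finitely many fibers.
\end{proof}

\section{Comparison of Ricci-flat metrics}

\subsection{Volumes of balls}

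Let $(M,g)$ be a compact Ricci-flat manifold of real dimension $m$ and
diameter $D$. Balls are closed, and $\avg$ denotes the average with
respect to $\mu$. The constants in this subsection depend only on $m$.
The Bishop--Gromov theorem gives
\begin{equation}\label{BG}
\mu(B(x,\lambda\rho))\leq\lambda^m\mu(B(x,\rho))\quad(\lambda\geq1),
\qquad \mu(B(x,\rho))\leq C\rho/D .
\end{equation}
For the second inequality, apply the first to two balls of radii
$d(x,x')\pm\rho$ around a point $x'$ with $d(x,x')\geq D/2$.

Let $g'$ be another metric on $M$, and put $a=(\tr_gg')^{1/2}$. The
$g'$-length of a curve is at most the integral of $a$ along it. Hence
the segment inequality \cite[Theorem 2.11]{CC1} gives, for any
$g$-ball $\mathcal B$ of radius $\rho$,
\begin{equation}\label{segment}
\avg_{\mathcal B\times\mathcal B}d_{g'}\leq C\rho\,\avg_{2\mathcal B}a .
\end{equation}
The same holds for a convex Euclidean domain of diameter $\rho$, with
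both averages taken over that domain.

We also need a standard consequence of doubling and the Poincar\'e
inequality (see \cite{HK}). If $u\in W^{1,2}(M)$ and $\lambda>0$, then
\begin{equation}\label{lip}
u\text{ is $C\lambda$-Lipschitz outside a set of measure at most }
\frac C\lambda\int|\nabla u|\,d\mu .
\end{equation}

\begin{definition}
The {\bf entropy} of $g$ at scale $\rho$ is
\[
H_g(\rho)=-\int_M\log\mu(B(x,\rho))\,d\mu(x).
\]
\end{definition}

The entropy is non-increasing, vanishes for $\rho\geq D$, and by
\eqref{BG} it satisfies
\begin{equation}\label{entropy-diam}
H_g(\rho)\geq\log(D/\rho)-C .
\end{equation}

Let $Y$ be a limit of a sequence $g_i$, with limit measure $\mu_Y$.
Volumes of balls converge, so $H_{g_i}(\rho D(g_i))\to H_Y(\rho)$. At
a point whose tangent cone is $\R^k$, the ratio
$\mu_Y(B(x,2\rho))/\mu_Y(B(x,\rho))$ tends to $2^k$ as $\rho\to0$.
Using \eqref{BG} for dominated convergence, we obtain
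\begin{equation}\label{dimension}
\dim Y=\lim_{\rho\to0}\frac{\log\mu_Y(B(x,\rho))}{\log\rho}
\ \ \text{for a.e. }x,\qquad
\dim Y=\lim_{\rho\to0}\frac{H_Y(\rho)}{\log(1/\rho)} .
\end{equation}

\subsection{Entropy and periods}

\begin{theorem}\label{comparison}
Let $g,g'$ be hyperk\"ahler metrics of volume 1, with periods $P,P'$.
Then for all $\rho>0$
\[
H_{g'}\bigl(\sqrt{\Delta(P,P')}\,\rho\bigr)\leq H_g(\rho)+C,
\]
where $C$ depends only on $n$.
\end{theorem}

\begin{proof}
{\bf Step 1.} Suppose that $g$ and $g'$ are K\"ahler for the same
complex structure, with K\"ahler forms $\omega,\omega'$. Then they
have the same measure $\mu$, which is proportional to
$\Omega^n\wedge\overline\Omega{}^n$. By the Fujiki relation,
\[
\int\tr_gg'\,d\mu
=4n\,\frac{\int\omega'\wedge\omega^{2n-1}}{\int\omega^{2n}}
=4n\,\frac{q(\omega,\omega')}{q(\omega)}=4n\,\Delta .
\]
Thus $\int a\,d\mu\leq C\sqrt\Delta$. Put
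\[
\theta(x)=\frac1{\sqrt\Delta\,\rho}\,\avg_{B_g(x,\rho)}d_{g'}(x,\cdot).
\]
Choose a maximal $\rho$-separated set $\{x_i\}$ for $g$, and put
$\mathcal B_i=B_g(x_i,2\rho)$. If $d_g(x,x_i)\leq\rho$, then
$B_g(x,\rho)$ is contained in $\mathcal B_i$ and has comparable
measure. The balls $2\mathcal B_i$ have bounded overlap. Summing
\eqref{segment} over $i$ therefore gives $\int\theta\,d\mu\leq C$.

At least half of the ball $B_g(x,\rho)$ lies in
$B_{g'}(x,2\theta(x)\sqrt\Delta\rho)$. By \eqref{BG} for $g'$,
\[
\mu(B_g(x,\rho))\leq
2\,(1+2\theta(x))^{4n}\,\mu\bigl(B_{g'}(x,\sqrt\Delta\rho)\bigr).
\]
Take logarithms and integrate. Since $\log(1+2\theta)\leq2\theta$,
this proves the inequality.

{\bf Step 2.} In general, choose bases as in \eqref{svd}, and consider
the chain of positive 3-planes
\[
P=\langle v_1,v_2,v_3\rangle,\quad \langle v_1',v_2,v_3\rangle,\quad
\langle v_1',v_2',v_3\rangle,\quad \langle v_1',v_2',v_3'\rangle=P' .
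\]
Consecutive members share a 2-plane, and the three values of $\Delta$
are $c_1,c_2,c_3$.

Assume first that none of the three shared 2-planes is orthogonal to a
non-zero integral class. Take the complex structure induced by $g$
with period plane $\langle v_2,v_3\rangle$ and K\"ahler class a
positive multiple of $v_1$. Its K\"ahler cone is the whole positive
cone, by Theorem \ref{torelli} (ii), so it contains $v_1'$. Yau's
theorem gives a metric whose period is the second member of the chain,
and Step 1 applies to it. Repeat this twice. The last metric has
period $P'$, so it is isometric to $g'$ by Theorem \ref{torelli}
(iii). The three inequalities combine to the required one.

The assumption holds after moving the whole chain by a very general
element of $O(\Lambda_\R)$. Let this element tend to the identity. The
general case follows from the last assertion of
Theorem \ref{torelli}.
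\end{proof}

\begin{corollary}\label{monotone}\hfill
\begin{description}
\item[(i)] $D(g')^2\leq C\,\Delta(P,P')\,D(g)^2$.
\item[(ii)] Let $g_i,g_i'$ be sequences with limits $Y,Y'$. If
$D(g_i')^2\geq c\,\Delta(P_i,P_i')\,D(g_i)^2$, then
$\dim Y'\leq\dim Y$.
\item[(iii)] If $P_i\sim P_i'$, then $D(g_i)\asymp D(g_i')$ and
$\dim Y=\dim Y'$.
\end{description}
\end{corollary}

\begin{proof}
For (i), take $\rho=D(g)$ in Theorem \ref{comparison} and use
\eqref{entropy-diam}. In (ii) the theorem gives
$H_{g_i'}(\rho D(g_i'))\leq H_{g_i}(\sqrt c\,\rho D(g_i))+C$. Pass to
the limit and use \eqref{dimension}. Part (iii) follows from (i) and
(ii), applied in both directions.
\end{proof}

\subsection{Flat boxes}

\begin{definition}\label{def-box}
A {\bf flat box} in a compact Ricci-flat manifold $(M,g)$, with
constant $A$, is an open subset $Q\subset M$ identified with a
Euclidean box $\prod_j(0,L_j)$, with metric $g_0$, such that:
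\begin{description}
\item[(1)] $\mu|_Q$ lies between $A^{-1}$ and $A$ times the Lebesgue
probability measure of the box;
\item[(2)] $\int_Q\tr_{g_0}g\,d\mu\leq A$;
\item[(3)] each coordinate of the box extends to a function
$u_j\in W^{1,2}(M)$ with $\int_M|\nabla u_j|_g^2\,d\mu\leq A$.
\end{description}
The numbers $L_j$ are the {\bf sides} of the box.
\end{definition}

\begin{claim}\label{box-claim}
If $(M,g)$ contains a flat box, then $D(g)\asymp L:=\max L_j$, with
constants depending only on $A$ and $\dim M$. Consider a sequence of
such manifolds with fixed $A$, in which $k$ of the sides are
$\asymp L$ and the others are $o(L)$. Then every limit has
dimension $k$.
\end{claim}

\begin{proof}
{\bf Upper bounds.} By (1), (2) and the Euclidean form of
\eqref{segment}, the average of $d_g$ over $Q\times Q$ is at most
$CL$. So some ball of radius $CL$ has measure at least $c$. By
\eqref{BG}, $D(g)\leq CL$.

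Now fix a positive integer $N$, and cut each of the $k$ long sides
into $N$ equal parts. This gives $N^k$ small boxes. Far enough in the
sequence, they have Euclidean diameter at most $CL/N$. On at least
half of them the average of $(\tr_{g_0}g)^{1/2}$ is at most $C$. On
each of these, the average of $d_g$ over pairs of points is at most
$CL/N$. It follows that the points $x$ with
\[
\mu(B(x,CL/N))\geq cN^{-k}
\]
form a set of measure at least $c$. The constants do not depend on
$N$. The same then holds in the limit, and \eqref{dimension} gives
$\dim Y\leq k$.

{\bf Lower bounds.} Let $u\colon M\to\R^k$ be formed by the functions
$u_j$ of the long sides. By (3) and \eqref{lip}, the map $u$ is
$C$-Lipschitz on a subset $G\subset Q$ with $\mu(G)\geq c$. By (1),
for every $x$ and $\rho$,
\[
\mu(G\cap B(x,\rho L))\leq C\rho^k .
\]
For a single manifold this holds with $k=1$, using the longest side,
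and it shows that $D(g)\geq cL$.

Along a subsequence, the measures $\mu|_G$ converge to a non-zero
measure $\nu\leq\mu_Y$ with $\nu(B(x,\rho))\leq C\rho^k$. The measure
$\mu_Y$ is doubling, so the Lebesgue differentiation theorem applies.
It gives $\mu_Y(B(x,\rho))=O(\rho^k)$ on a set of positive
$\mu_Y$-measure. By \eqref{dimension}, $\dim Y\geq k$.
\end{proof}

\section{Collapse along parabolic classes}

\subsection{Flat boxes in a degeneration}

\begin{proposition}\label{boxes}
The metrics of Proposition \ref{families} contain flat boxes, with a
constant independent of $y\geq y_0$ and $s$. Up to bounded factors,
the squares of the $4n$ sides are as follows.

In cases (a) and (b), with depth $p$ and K\"ahler class $h$, there are
$p$ pairs $(y,y^{-1})$ and $2n-p$ pairs $(1,1)$.

In case (c), with K\"ahler class $l+sh$, there is an integer
$e\in\{0,\dots,n\}$ such that there are
\[
\begin{array}{ll}
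e\text{ pairs }(y,y^{-1}),& n-e\text{ pairs }(1,1),\\[1mm]
n-e\text{ pairs }(sy,sy^{-1}),\qquad& e\text{ pairs }(s,s).
\end{array}
\]
\end{proposition}

\begin{proof}
{\bf Step 1: a chart which carries a definite part of the volume.}
After a base change, choose a semistable model $\mathcal X$. Regard
$\Theta_\tau$ as a rational section of the relative logarithmic
canonical bundle. Its divisor is supported on the central fiber.
Multiply it by a power of $\tau$ so that this divisor is effective and
does not contain the whole central fiber.

Let $Z$ be a stratum of the central fiber which is not contained in
the divisor, and which is cut out by the largest possible number
$p'+1$ of components. Integration in local coordinates gives
$\int|\Theta_\tau|^2\asymp y^{p'}$ (see \cite{BJ}). Thus $p'$ is the
depth $p$.

Near a general point of $Z$, choose rational functions
$z_0,\dots,z_p$ and $w_1,\dots,w_{2n-p}$ which are local coordinates
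on $\mathcal X$, with $\tau=z_0\cdots z_p$. Put $\zeta_j=\log z_j$ for
$1\leq j\leq p$. In this chart on $X_\tau$,
\begin{equation}\label{measure}
\mu\asymp y^{-p}\cdot(\text{Lebesgue measure in }\zeta,w).
\end{equation}

{\bf Step 2: adapted rational functions.} Choose positive numbers
$x_0,\dots,x_p$ with sum 1 which are linearly independent over $\Q$.
Let $v$ be the monomial valuation of $\C(\mathcal X)$ with
$v(z_j)=x_j$. Its value group has rational rank $p+1$, and its residue
field is $\C(Z)$.

We choose rational functions $\phi_1,\dots,\phi_p$ and
$\psi_1,\dots,\psi_{2n-p}$ with two properties:
\begin{itemize}
\item $v(\tau),v(\phi_1),\dots,v(\phi_p)$ are linearly independent
over $\Q$;
\item $v(\psi_i)=0$, and the residues of the $\psi_i$ form a
transcendence basis of $\C(Z)$.
\end{itemize}
In cases (a) and (b), take $\phi_j=z_j$ and $\psi_i=w_i$, and give all
of them {\bf weight} 1.

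In case (c) we have $p=n$. Let $K\subset\C(\mathcal X)$ be the
function field of the total space of the bases of the Lagrangian
fibrations. It contains $\tau$, and has transcendence degree $n+1$
over $\C$. Apply Abhyankar's inequality to $K/\C$ and to
$\C(\mathcal X)/K$. Since equality holds for $\C(\mathcal X)/\C$, it
holds for $K/\C$. So, for some $e$, the valuation $v|_K$ has rational
rank $e+1$, and its residue field has transcendence degree $n-e$. We
may therefore take $e$ of the $\phi_j$ and $n-e$ of the $\psi_i$ in
$K$. Give these weight 1. Complete the two lists by $n-e$ of the $z_j$
and $e$ of the $w_i$, and give these weight $s$.

{\bf Step 3: the box.} Fix a general point $w^0\in Z$, and consider
the region
\[
|\operatorname{Re}\zeta_j+yx_j|<\delta y,\qquad |w-w^0|<\delta,
\]
with $\delta>0$ small. Each of our functions is a quotient of two
convergent power series in $z_0,\dots,z_p$, with coefficients
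depending on $w$. Each series has a single monomial of smallest
$v$-value. On the region, the other monomials are smaller by a factor
$O(\exp(-cy))$. Hence
\begin{equation}\label{asymptotic}
(\log\phi,\psi)=
\bigl(E\zeta+b(w)+y\,b_0,\ \bar\psi(w)\bigr)+O(\exp(-cy)).
\end{equation}
Here $E$ is an integral matrix, $b$ is holomorphic, $b_0$ is constant,
and $\bar\psi$ is the tuple of residues. By the choices of Step 2, the
matrix $E$ is invertible and $\bar\psi$ is a local biholomorphism. By
Cauchy's inequalities, \eqref{asymptotic} can be differentiated on a
smaller region.

Thus $(\log\phi,\psi)$ is uniformly bi-Lipschitz in $(\zeta,w)$ there.
Its image contains a box in which the $\operatorname{Re}\log\phi_j$
range over intervals of length $\delta'y$, and all the other real
coordinates range over intervals of length $\delta'$. For small
$\delta'$ the arguments of the $z_j$ vary by less than 1, so the box
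embeds as an open subset $Q\subset X_\tau$. Condition (1) of
Definition \ref{def-box} follows from \eqref{measure}.

{\bf Step 4: intersection numbers.} List the $\phi_j$ and $\psi_i$ as
$F_1,\dots,F_{2n}$, with weights $a_1,\dots,a_{2n}$. We attach to
$F_j$ a smooth non-negative area form $\beta_j$ on $\C P^1$. If $F_j$
is one of the $\psi$, take the Fubini--Study form. If it is one of the
$\phi$, take
\[
\beta_j=\frac1y\,\chi\!\left(\frac{\log|\phi|}y\right)
\frac{\sqrt{-1}\,d\phi\wedge d\bar\phi}{|\phi|^2},
\]
where $\chi\geq0$ is a fixed compactly supported function, equal to 1
on a large interval. The masses of all these forms are bounded
independently of $y$. Put $\omega_0=\sum a_jF_j^*\beta_j$. On $Q$ this
form is uniformly equivalent to a flat metric $g_0$, with the sides
listed in the statement.

Let $\omega$ be the Ricci-flat form, and put $V=\int\omega^{2n}$. Then
$V\asymp\prod a_j$, because $V\asymp s^n$ in case (c). By
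\eqref{measure},
\begin{equation}\label{det}
\omega_0^{2n}\asymp V\mu=\omega^{2n}\quad\text{on }Q .
\end{equation}

Every $F_j$ is a quotient of two sections of a fixed multiple of $h$.
If $F_j\in K$, it is a quotient of two sections of a fixed multiple of
$l$. Let $\pi\colon\widetilde X\to X_\tau$ resolve the indeterminacies
of all the $F_j$. On $\widetilde X$ the form $\omega_0$ is smooth and
semipositive, and the class $C\pi^*[\omega]-[\omega_0]$ is
pseudoeffective, with $C$ independent of $y$ and $s$. Both
$[\omega_0]$ and $\pi^*[\omega]$ are nef. We may therefore replace the
factors $[\omega_0]$ by $C\pi^*[\omega]$ one at a time, and obtain
\begin{equation}\label{mixed}
\int\omega\wedge\omega_0^{2n-1}\leq CV,\qquad
\int\omega_0\wedge\omega^{2n-1}\leq CV .
\end{equation}
The first inequality and \eqref{det} give condition (2).

Each Euclidean coordinate of $(Q,g_0)$ is the restriction of
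$u\circ F_j$, where $u$ is a Lipschitz function on $\C P^1$ with
$\sqrt{-1}\,\partial u\wedge\bar\partial u\leq Ca_j\beta_j$. To
construct $u$, truncate $\log|\phi|$, or cut off $\arg\phi$,
$\operatorname{Re}\psi$ or $\operatorname{Im}\psi$, and rescale. The
function $u\circ F_j$ is bounded, and locally Lipschitz outside an
analytic subset of codimension at least 2. By the second inequality in
\eqref{mixed} its Dirichlet integral is at most $C$. This is
condition (3).
\end{proof}

\subsection{The diameter and the dimension of the limit}

Fix a frame. For each $t$, choose a metric $g(t)$ of volume 1 whose
period $P$ satisfies $\Delta(P,P(t))\leq2$, and put
\[
\cD(t)=\log D(g(t))^2 .
\]
In this subsection the sign $\approx$ means equality up to a bounded
error. By Corollary \ref{monotone} (iii), the choice of $g(t)$ affects
neither $\cD$, up to such an error, nor the dimensions of limits.

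Combine Propositions \ref{families} and \ref{boxes} with
Claim \ref{box-claim}. In case (c), put $y=\exp(2T)$ and
$s=\exp(-2u)$. Rescaling to volume 1 multiplies the squared sides by
$\exp(u)$, up to a bounded factor. Their logarithms become
\[
\begin{array}{ll}
u\pm2T\ \ (e\text{ times each}),& u\ \ (2n-2e\text{ times}),\\[1mm]
-u\pm2T\ \ (n-e\text{ times each}),\qquad& -u\ \ (2e\text{ times}).
\end{array}
\]
We obtain the following, for $T,u\geq0$. Bounded values of $T$ are
covered by Corollary \ref{monotone} (iii).

\begin{description}
\item[(A)] $\cD(T,0,0)\approx T$. As $T\to\infty$, limits have
dimension $2n$.
\item[(B)] $\cD(T,T,0)\approx2T$. As $T\to\infty$, limits have
dimension $n$.
\item[(C$_+$)] If $e>0$, then $\cD(T,T,u)\approx2T+u$. As
$T,u\to\infty$, limits have dimension $e$.
\item[(C$_0$)] If $e=0$, then $\cD(T,T,u)\approx\max(u,2T-u)$. As
$T,u\to\infty$, limits have dimension $2n$, $3n$ or $n$, according as
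$u-T$ tends to $+\infty$, stays bounded, or tends to $-\infty$.
\end{description}

The integer $e$ can be recovered from the diagonal ray $P(T,T,T)$.
Along it, $\cD\approx T$ if $e=0$. Otherwise $\cD\approx3T$, and $e$
is the dimension of the limits. Two frames with the same
$I=\langle l_1,l_2,l_3\rangle$ give two splittings of the filtration
$I\subset I^\perp\subset\Lambda_\Q$, so their diagonal rays are
equivalent under $\sim$. Hence $e$ depends only on $I$, and it is
invariant under $\Gamma$.

\begin{definition}\label{def-e}
We denote this integer by $e(I)$. By Step 2 above, $e(I)+1$ is the
rational rank of the valuation induced on the base of a Lagrangian
fibration degenerating at $I$.
\end{definition}

In particular, (C$_+$) and (C$_0$) remain true, with the same $e$,
after the three coordinates are permuted.

\begin{claim}\label{sandwich}
Let $t'\leq t\leq t''$ coordinatewise, and assume that
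$\cD(t'')-\cD(t')\approx\|t''-t'\|$. Then
$\cD(t)-\cD(t')\approx\|t-t'\|$. For sequences of such triples, with
limits $Y',Y,Y''$, one has $\dim Y''\leq\dim Y\leq\dim Y'$.
\end{claim}

\begin{proof}
By \eqref{flat} and Corollary \ref{monotone} (i),
\[
\cD(t)-\cD(t')\leq\|t-t'\|+C,\qquad \cD(t'')-\cD(t)\leq\|t''-t\|+C .
\]
The right-hand sides add up to $\|t''-t'\|+2C$. So both inequalities
are equalities up to a bounded error, and
Corollary \ref{monotone} (ii) applies to both pairs.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main-dim} and \ref{main-diam}]
By Theorem \ref{siegel}, \eqref{eps} and Corollary \ref{monotone}
(iii), it suffices to treat the metrics $g(t)$ of one frame, with
$t_1\geq t_2\geq t_3\geq0$ and $\epsilon_j\asymp\exp(-t_j)$. A bounded
coordinate may be replaced by 0. For bounded $t_3$ the two formulas of
Theorem \ref{main-diam} agree.

{\bf Case 1: $t_2=t_3=0$.} Both theorems follow from (A).

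{\bf Case 2: $r\geq2$ and $t_3=0$.} Take $t'=(t_2,t_2,0)$ and
$t''=(t_1,t_1,0)$. By (B), Claim \ref{sandwich} applies. It gives
$\cD(t)\approx t_1+t_2$, and $\dim Y=n$ when $t_2\to\infty$.

{\bf Case 3: $r=3$ and $e>0$.} Take $t'=(t_3,t_3,t_3)$ and
$t''=(t_1,t_1,t_1)$. By (C$_+$), Claim \ref{sandwich} applies. It
gives $\cD(t)\approx t_1+t_2+t_3$, and $\dim Y=e$ when $t_3\to\infty$.

{\bf Case 4: $r=3$ and $e=0$.} Take $t'=(t_2,t_2,t_3)$ and
$t''=(t_1,t_1,t_3)$. By (C$_0$), we have $\cD(t')\approx2t_2-t_3$ and
$\cD(t'')\approx2t_1-t_3$. Claim \ref{sandwich} gives
$\cD(t)\approx t_1+t_2-t_3$.

Now let $t_3\to\infty$. If $t_2-t_3\to\infty$, then both $Y'$ and
$Y''$ have dimension $n$, and so does $Y$. If $t_2-t_3$ is bounded,
replace $t$ by $(t_1,t_3,t_3)$, and apply (C$_0$) with the coordinates
permuted. The dimension is $3n$ if $t_1-t_3$ is bounded, and $2n$ if
$t_1-t_3\to\infty$. This is the last line of the table.

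Finally, the formulas for $\cD$ show that
\begin{equation}\label{rough}
c\,\epsilon_1^{-1}\leq D(g)^2\leq C\,\epsilon_1^{-3}.
\end{equation}
So a sequence collapses exactly when $\epsilon_1\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-syz}]
If $D(g)$ is large enough, then \eqref{rough} gives
$\epsilon_1^2<\min(1,2/B)$. A shortest non-zero integral class is then
parabolic. By Claim \ref{nef} it is nef for an induced complex
structure, and Theorem \ref{SYZ} gives the fibration. The threshold
depends only on $n$ by Remark \ref{finite}.
\end{proof}

\subsection{Examples in complex dimension four}\label{examples}

Let $S_\tau$ be a K3 surface given as a double plane
$\xi^2=f_\tau(a,b)$, with $\deg f_\tau=6$ and symplectic form
$\sigma=da\wedge db/\xi$. Let $X_\tau$ be the Beauville--Mukai system
of degree 2 line bundles on the preimages of lines. It is a
hyperk\"ahler fourfold birational to $S_\tau^{[2]}$. Its Lagrangian
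fibration sends a pair of points to the line through their images in
the plane, and its measure $\mu$ comes from the product measure on
$S_\tau\times S_\tau$.

In both examples below $\int|\sigma|^2\asymp y$, so $X_\tau$ has depth
2. We replace Steps 1 and 2 of Proposition \ref{boxes} by explicit
charts and functions. Steps 3 and 4 then apply unchanged.

\begin{example}
Let $f_\tau=f+\tau^4$, where $f$ is a general sextic vanishing to
order 4 at the origin, with leading form $f_4$. Put $a=z$ and $b=zw$.
For $|\tau|\ll|z|\ll1$, the form $\sigma$ is asymptotic to
\[
\frac{dz}z\wedge\frac{dw}{\sqrt{f_4(1,w)}} .
\]
Consider pairs of points with $|z_j|$ near $|\tau|^{x_j}$, where
$0<x_1<x_2<1$. The line through them is $b=\psi a+\phi$, where, to
leading order,
\[
\psi=w_1,\qquad \phi=z_2(w_2-w_1).
\]
These two functions come from the base. Complete them by the symmetric
functions $z_1+z_2$ and $w_1+w_2$. We obtain a box with $e=1$. As
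$y\to\infty$ and $s\to0$, the metrics in the classes $l+sh$ have only
one-dimensional limits.
\end{example}

\begin{example}
Let $f_\tau=f_3^2+\tau f_6$, with $f_3$ and $f_6$ general, and put
$z=\xi-f_3$. For $|\tau|^{1/2}\ll|z|\ll1$, the point $(a,b)$ is close
to the cubic curve $f_3=0$. There $\sigma$ is asymptotic to the
product of $dz/z$ and a holomorphic 1-form on the cubic. The line
through two such points is close to a secant of the cubic. Its two
coefficients have valuation 0 and algebraically independent residues.
Complete them by $z_1+z_2$ and $z_1z_2$. We obtain a box with $e=0$.
For $s=1/y$ the limits have dimension 6.
\end{example}

The dimensions 4 and 2 are given by (A) and (B). This proves the
following.

\begin{corollary}
The dimensions of collapsed limits of hyperk\"ahler manifolds of
complex dimension 4 with $b_2\geq5$ are exactly $1$, $2$, $4$ and $6$.
\end{corollary}

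\subsection{Parabolic nef currents}\label{currents}

Uniqueness of the positive current in a parabolic class was studied in
\cite{SSV}. Fu and Ouyang \cite{FO} proved that on a K3 surface it is
equivalent to the shrinking of the nearby Ricci-flat metrics to a
point. We use one direction of their criterion, which holds in any
dimension.

\begin{corollary}
Let $\eta\neq0$ be a parabolic nef class on $M$. Assume that $\eta$
does not lie in $I\otimes\R$ for any rational isotropic subspace $I$
with $\dim I\leq2$, or with $\dim I=3$ and $e(I)>0$. Then, for any
K\"ahler class $\kappa$, the diameter of the Ricci-flat metric in the
class $\eta+s\kappa$ tends to 0 as $s\to0$. Moreover, $\eta$ contains
exactly one closed positive $(1,1)$-current.
\end{corollary}

\begin{proof}
Let $\eta^*\in\langle\eta,\kappa\rangle$ be the parabolic class with
$q(\eta,\eta^*)=1$. The class $\eta+s\kappa$ is proportional to
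$\exp(T)\eta+\exp(-T)\eta^*$, with $\exp(-2T)\asymp s$. Let $g_T$ be
the corresponding metric of volume 1, and let $|\cdot|_T$ be its norm
on $\Lambda_\R$ and on the exterior powers. We have to show that
$\exp(-T)D(g_T)^2\to0$.

Take independent integral vectors realizing those $\epsilon_j$ which
are less than 1. If there are three of them and $e=0$, omit the third.
Let $\xi_T$ be their exterior product. Theorem \ref{main-diam} and
Hadamard's inequality give $D(g_T)^2\leq C/|\xi_T|_T$.

Suppose that $|\xi_T|_T\leq C\exp(-T)$ along a sequence $T\to\infty$.
The norm contracts $\eta$ by the factor $\exp(-T)$, expands $\eta^*$
by the inverse factor, and is constant on their orthogonal complement.
So $|\xi_T|_0\leq C$. Since $\xi_T$ is integral, it is equal to a
fixed $\xi$ along a subsequence. The estimate $|\xi|_T=O(\exp(-T))$
forces $\xi$ to be divisible by $\eta$. Then $\eta$ lies in the real
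span of the chosen vectors, contrary to the assumption. This proves
the first assertion.

A nef class contains a closed positive current, by weak compactness.
Let two such currents differ by $dd^c\phi$, with $\int\phi\,d\mu=0$;
the measure $\mu$ does not depend on $s$. For the metric in the class
$\eta+s\kappa$, the Laplacian of $\phi$ is the difference of the
traces of the two currents. Their masses with respect to $\mu$ are
bounded by a constant depending only on $n$. On a Ricci-flat manifold
the Green function has $L^1(\mu)$-norm at most $C$ times the squared
diameter \cite{CL}. Hence $\|\phi\|_{L^1(\mu)}\to0$ as $s\to0$, and
$\phi=0$.
\end{proof}

\end{document}
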